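\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Cond}[Th]{Condition}
\newtheorem{Rm}[Th]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Net}{\mathcal N}
\newcommand{\av}[1]{[\![#1]\!]}

\begin{document}
\title{On Doubling Subsets of Nonnegatively Curved Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A set of $N$ points may require distortion of order $\sqrt{\log N}$ in Hilbert
space if it is doubling, and also if it lies in a space of nonnegative
curvature. We show that the two properties together bring the distortion down
to a power of $\log\log N$. More precisely, $N$ points of doubling dimension $n$
in a nonnegatively curved Alexandrov space of any dimension, for instance in
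quadratic Wasserstein space, embed with distortion $O((n+\log\log N)^{12})$. For
such sets the factor $\theta^{-1/2}$ in Assouad's theorem on
$(1-\theta)$-snowflakes drops to a power of $\log(1/\theta)$. It follows that,
up to a power of $\log\log N$, no nonnegatively curved space is a better host
for a doubling metric than Hilbert space. The proof rests on a stability
property of means: along the random walk of an optimal dual stress, a typical
point is almost the mean of a measure that gives substantial weight to the next
position of the walk. Whether the term $\log\log N$ can be removed remains open.
\end{abstract}

\noindent{\it AMS 2020 Subject Classification:} Primary 30L05; Secondary 46B85,
53C23, 60J27

\section{Introduction}\label{intro:scn}

Many spaces of geometric objects are nonnegatively curved. Among them are
Hilbert spaces modulo groups of isometries and the Wasserstein spaces
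$\mathcal P_2(\mathbb R^D)$, cf. \cite{St06}. Their dimension is large or
infinite, while the subsets of interest often have small intrinsic dimension.
This paper asks how faithfully such a subset can be represented in Hilbert
space.

The \emph{distortion} of an injective map between metric spaces is the product
of its Lipschitz constant and that of its inverse. We write $c_Y(X)$ for the
infimal distortion of maps $X\to Y$, and $c_2(X)$ if $Y$ is Hilbert space.
Intrinsic dimension is measured by packing.

\begin{Def}
A metric space has \emph{doubling dimension at most $n$}, $n\geq1$, if for
$0<\delta\leq R$ every $\delta$-separated subset of a ball of radius $R$ has at
most $(4R/\delta)^n$ points.
\end{Def}

This property passes to subsets. It holds if every ball can be covered by $2^n$
balls of half the radius. Curvature will enter only through the following
inequality, where $|\lambda|$ denotes total mass.

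\begin{Cond}\label{LSS:cond}
For every $z\in X$ and every finitely supported measure $\lambda\geq0$ on $X$,
$$\sum_{x,y}\lambda(x)\lambda(y)\,d(x,y)^2~\leq~2|\lambda|\sum_x\lambda(x)\,d(z,x)^2\,.$$
\end{Cond}

By \cite{LS97} and \cite{St99}, Condition \ref{LSS:cond} holds in every subset
of an Alexandrov space of nonnegative curvature, of finite or infinite
dimension. For a quotient of Hilbert space it is obtained by lifting all points
as close as possible to one fixed lift of $z$.

Taken separately, neither hypothesis gives small distortion. Every $N$-point
space has $c_2(X)=O(\log N)$, see \cite{Bo85}. In bounded doubling dimension
this improves to $O(\sqrt{\log N})$ by \cite{GKL03}, and the bound is
$O(\sqrt{n\log N})$ by \cite{KLMN05}. The graphs of \cite{La02} and \cite{LP01}
show that the order $\sqrt{\log N}$ is attained. On the other side,
\cite{ANN18} proved that the square root of every finite metric embeds almost
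isometrically into $\mathcal P_2(\mathbb R^3)$, so the order $\sqrt{\log N}$
also occurs in nonnegative curvature.

If the \emph{ambient} space is nonnegatively curved and of finite dimension, the
distortion is bounded in terms of that dimension. This is due to \cite{Zo19},
following work and a conjecture of \cite{EB18}. The argument excludes large
configurations with small rough angles. A doubling subset of an infinite
dimensional space may well contain such configurations, as snowflaked curves
do, and its convex hull need not be doubling. For subsets of Wasserstein space
defined by moment bounds, \cite{LM26} obtain bi-H\"older embeddings. For
doubling subsets we know of no earlier bound on the distortion that is of
smaller order than $\sqrt{\log N}$.

Our main result improves this order exponentially, cf. Table \ref{bounds:tab}.
In particular, it settles the exponent of $\log N$ in the worst case
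distortion, which turns out to be zero. It falls short of a bound independent
of $N$, which would be the full analog of Zolotov's theorem.

\begin{table}[h!]
\centering
\fbox{\begin{tabular}{l|l}
hypothesis on the $N$ points & worst case of $c_2$\\ \hline
bounded doubling dimension & of order $\sqrt{\log N}$\\
nonnegative curvature & at least of order $\sqrt{\log N}$\\
both & $O((\log\log N)^{12})$
\end{tabular}}
\caption{\it Euclidean distortion under the two hypotheses. The last line is
Theorem \ref{main:th}.\label{bounds:tab}}
\end{table}

A consequence concerns the problem of recognizing the finite subsets of
nonnegatively curved spaces, cf. \cite{AKP24} and \cite{ANN18}. For doubling
metrics, its bi-Lipschitz version reduces, up to a power of $\log\log N$, to the
computation of $c_2$, which is a semidefinite program.

The usual embeddings of doubling spaces pay a fixed price at every scale. We
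pay only for the decrease of a monotone quantity, namely the value of the
semidefinite program of \cite{LLR95} restricted to the pairs above a given
scale. Where this value hardly decreases, we find weights on $X$ and a map into
Hilbert space that is nearly isometric and nearly harmonic for them. Doubling
forces such a map to be locally of low rank. This is a finite analog of the
theorems of \cite{CM97} and \cite{Kl10} on harmonic functions. Low rank in turn
makes typical points means of well spread measures, and at a mean Condition
\ref{LSS:cond} is very restrictive. The qualitative model for this last step is
the Hilbert structure of tangent cones at barycenters, cf. \cite{Yo12}.

Section \ref{results:scn} states the embedding theorems and reduces them to one
statement on a range of scales. Section \ref{tools:scn} collects the tools.
Section \ref{one-scale:scn} treats a single scale, with the proof of the rank
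bound placed in the appendix, and Section \ref{sum:scn} adds up the scales.
Throughout, $C$ and $c$ denote positive absolute constants that may change from
line to line, while numbered constants stay fixed.

\section{Embedding Doubling Sets into Hilbert Space}\label{results:scn}

The following theorem is proved in Section \ref{sum:scn}.

\begin{Th}\label{range:th}
Let $X$ be a finite metric space of doubling dimension at most $n$ that
satisfies Condition \ref{LSS:cond}. For every $r>0$ and every integer $J\geq2$
there is a $1$-Lipschitz map $f:X\to\ell_2$ with
$$\|f(x)-f(y)\|~\geq~\frac{d(x,y)}{C(n+\log J)^{11}}\qquad\mbox{whenever }r\leq d(x,y)<2^Jr\,.$$
\end{Th}

To combine different ranges we use the maps $T_R:\ell_2\to\ell_2$ of \cite{Sc38},
for which $\|T_Ru-T_Rv\|^2=R^2(1-e^{-\|u-v\|^2/R^2})$ and hence
\begin{equation}\label{trunc:eq}
\tfrac12\min(\|u-v\|,R)~\leq~\|T_Ru-T_Rv\|~\leq~\min(\|u-v\|,R)\,.
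\end{equation}
In the next two proofs, $r_i=2^{iJ}$ for $i\in\mathbb Z$, the map $f_i$ is that
of Theorem \ref{range:th} for $r=r_i$, and $D=C(n+\log J)^{11}$ is the
denominator there. Summands of direct sums are translated so that they vanish at
a common point.

\begin{Th}[Embedding Theorem]\label{main:th}
Let $X$ be a metric space with $N\geq16$ points and of doubling dimension at most
$n$ that satisfies Condition \ref{LSS:cond}. Then
$$c_2(X)~\leq~C\,(n+\log\log N)^{12}\,.$$
\end{Th}

\begin{proof}
We contract short distances, a device used by \cite{Ma96}. We may assume
$n\leq\log_2N$. Then $J=O(\log N)$ can be chosen such that $2^J$ exceeds any
prescribed absolute multiple of $nND$.

Let $d_i$ be the shortest path pseudometric obtained by giving length zero to all
pairs with $d\leq r_{i-1}$. Then $d-Nr_{i-1}\leq d_i\leq d$. On a maximal
$2Nr_{i-1}$-separated set $\Net_i$ we thus have $d/2\leq d_i\leq d$. So
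$(\Net_i,d_i)$ has doubling dimension at most $Cn$, and $f_i$ is $2$-Lipschitz
on it. By \cite{LN05}, a Banach space valued Lipschitz map on a subset of
doubling dimension $n$ of any metric space extends to the whole space with loss
of a factor $Cn$. Let $g_i$ be such an extension to $(X,d_i)$. Then
$\|g_i-f_i\|\leq CnNr_{i-1}\leq r_i/(4D)$ everywhere.

Set $f=\bigoplus_lT_{r_{l+1}}\circ g_l$ and suppose $r_i\leq d(x,y)<r_{i+1}$. The
summands with $l\geq i+2$ take the same value at $x$ and $y$. Those with $l=i$
and $l=i+1$ contribute at most $Cn\,d(x,y)$, and the others at most
$\sum_{l<i}r_{l+1}\leq2d(x,y)$. By (\ref{trunc:eq}), the summand $l=i$
contributes at least $d(x,y)/(4D)$.
\end{proof}

By \cite{As83}, the snowflake $(X,d^{1-\theta})$ of a space of bounded doubling
dimension has Euclidean distortion $O(\theta^{-1/2})$. Laakso's graphs with
$\theta=1/\log N$ show that this is optimal in general.

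\begin{Th}\label{snow:th}
Let $X$ be a metric space, not necessarily finite, of doubling dimension at most
$n$ that satisfies Condition \ref{LSS:cond}. Then for $0<\theta\leq1/2$,
$$c_2(X,d^{1-\theta})~\leq~C\big(n+\log(1/\theta)\big)^{11}\,.$$
\end{Th}

\begin{proof}
Passing to pointwise limits of Gram matrices, we may assume that $X$ is finite.
Take $J=\lceil1/\theta\rceil$, so that $2\leq(r_{l+1}/r_l)^\theta\leq3$, and set
$f=\bigoplus_lr_l^{-\theta}\,T_{r_{l+1}}\circ f_l$. If
$r_i\leq d=d(x,y)<r_{i+1}$, then
$$\frac{d^{1-\theta}}{2D}~\leq~\|f(x)-f(y)\|~\leq~\sum_{l\geq i}r_l^{-\theta}d+3\sum_{l<i}r_{l+1}^{1-\theta}~\leq~Cd^{1-\theta}\,,$$
since both series are geometric with ratio at most $1/2$.
\end{proof}

In the following corollary no curvature assumption is made on $X$.

\begin{Cor}\label{host:cor}
Let $X$ be a metric space with $N\geq16$ points and of doubling dimension at most
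$n$. For every metric space $Y$ that satisfies Condition \ref{LSS:cond},
$$c_Y(X)~\geq~\frac{c_2(X)}{C\,(n\log\log N)^{12}}\,.$$
\end{Cor}

\begin{proof}
Consider an embedding into $Y$ of distortion $D'$. We may assume
$D'\leq c_2(X)\leq C\log N$. The image has doubling dimension at most
$n(1+\log_4D')$, and Theorem \ref{main:th} applies to it.
\end{proof}

\begin{Rm}
A power of $n$ is unavoidable in Theorem \ref{main:th}. By the triangle
inequality, the square root of any metric satisfies Condition \ref{LSS:cond}. For
the square root of a bounded degree expander we have $n\leq\log_2N$, while the
spectral gap gives $c_2\geq c\sqrt{\log N}$.
\end{Rm}

\section{Stresses, Defects and Random Walks}\label{tools:scn}

From now on $X$ is as in Theorem \ref{range:th}. A \emph{stress} is a family of
weights $b_{xy}\geq0$ on the unordered pairs of distinct points. For a symmetric
function $\phi$ on pairs, and for maps $g,g'$ from $X$ to a Hilbert space, write
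$$b(\phi)=\sum_{\{x,y\}}b_{xy}\phi(x,y)\,,\qquad\Delta g=g(x)-g(y)\,,\qquad\En_b(g,g')=b\big(\langle\Delta g,\Delta g'\rangle\big)\,,$$
and $\En_b(g)=\En_b(g,g)$. The relation $\En_a\leq\En_b$ means that
$\En_a(g)\leq\En_b(g)$ for all $g$.

\paragraph{Duality.}
The matrices $(\|\Delta g\|^2)$ form a closed convex cone. Those coming from
$1$-Lipschitz maps form a compact convex set.

\begin{Lem}\label{dual:lem}
Let $a$ be a stress and let $A$ be the maximum of $\En_a(g)$ over all
$1$-Lipschitz $g:X\to\ell_2$. Then there is a stress $b$ with $\En_a\leq\En_b$
and $b(d^2)\leq A$.
\end{Lem}

\begin{proof}
A constant map satisfies the constraints $\|\Delta g\|^2\leq d^2$ strictly. Hence
there are Lagrange multipliers $b_{xy}\geq0$ with
$\En_a(g)-\En_b(g)+b(d^2)\leq A$ for all $g$. Now let $g$ be constant, and let $g$
be scaled to infinity.
\end{proof}

\paragraph{Defects.}
The \emph{defect} $\rho\geq0$ of a $1$-Lipschitz map $F:X\to\ell_2$ is given by
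$\rho^2=d^2-\|\Delta F\|^2$. In general it is far from satisfying a triangle
inequality. There is a substitute, however, at points $z$ for which $F(z)$ is
nearly a mean.

\begin{Lem}\label{mean:lem}
For every $z\in X$ and every measure $\lambda\geq0$,
$$\sum_{x,y}\lambda(x)\lambda(y)\rho(x,y)^2\leq2|\lambda|\sum_x\lambda(x)\rho(z,x)^2+2\Big\|\sum_x\lambda(x)\big(F(x)-F(z)\big)\Big\|^2.$$
\end{Lem}

\begin{proof}
With $u_x=F(x)-F(z)$, subtract the identity
$$\sum_{x,y}\lambda(x)\lambda(y)\|u_x-u_y\|^2=2|\lambda|\sum_x\lambda(x)\|u_x\|^2-2\Big\|\sum_x\lambda(x)u_x\Big\|^2$$
from Condition \ref{LSS:cond}.
\end{proof}

\paragraph{Random walks.}
A stress $b$ and a measure $\pi>0$ define the operator
$Lg(x)=\pi(x)^{-1}\sum_yb_{xy}(g(x)-g(y))$, for which
$\langle g,Lg'\rangle_\pi=\En_b(g,g')$. Let $P_t=e^{-tL}$, and let $(Z_t)$ be the
corresponding reversible Markov chain, started from $\pi/|\pi|$. The doubling of
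time in the next proof is as in \cite{Oh09}.

\begin{Lem}\label{walk:lem}
For all $t>0$ and all $g$,
$$\E\|g(Z_t)-g(Z_0)\|^2=\frac{2\langle g,g-P_tg\rangle_\pi}{|\pi|}\leq\frac{2t\,\En_b(g)}{|\pi|}\,,\qquad\E\,d(Z_0,Z_t)^2\leq\frac{2t\,b(d^2)}{|\pi|}\,.$$
\end{Lem}

\begin{proof}
The first assertion follows from the spectral theorem. Let
$\varphi(t)=\E\,d(Z_0,Z_t)^2$. Given $Z_t=z$, the points $Z_0$ and $Z_{2t}$ are
independent with law $P_t(z,\cdot)$. Thus Condition \ref{LSS:cond} gives
$\varphi(2t)\leq2\varphi(t)$. Hence
$\varphi(t)\leq2^l\varphi(2^{-l}t)\to t\varphi'(0)=2t\,b(d^2)/|\pi|$.
\end{proof}

\paragraph{Nets.}
In the proof of Theorem \ref{range:th}, doubling is used only through the
following estimate.

\begin{Lem}\label{net:lem}
If $\Net\subset X$ is $\delta$-separated and $R\geq\delta$, then for all $x\in X$,
$$\sum_{w\in\Net}e^{-d(x,w)/R}~\leq~(40nR/\delta)^n\,.$$
\end{Lem}

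\begin{proof}
The sum is at most $\sum_{l\geq1}(4lR/\delta)^ne^{1-l}$, and
$l^n\leq(2n)^ne^{l/2}$.
\end{proof}

\section{Flattening and Stability of Means}\label{one-scale:scn}

\subsection{Preliminaries}\label{prelim:scn}

Fix an integer $m\geq\max(n,m_0)$ and put
$$\mu=2^{-m}\,,\qquad k=\lceil C_1m^5\rceil\,,\qquad s=C_2m^2\,.$$
The absolute constants $C_1,C_2,C_3\geq1$ are determined, in this order, by
Theorem \ref{flat:th}, Lemma \ref{entropy:lem} and Theorem \ref{stable:th}. The
absolute constant $m_0$ is chosen last. It serves to make $\mu$ negligible against
the powers of $m$ that occur.

Throughout this section and the appendix, $b$ is a stress, $\En=\En_b$, and
$F:X\to\ell_2$ is a $1$-Lipschitz map with defect $\rho$. We assume that for some
$\varepsilon\in[\mu,2]$ the following hold.
\begin{enumerate}
\item[(A)] $b(d^2)\leq1$, and $\rho^2\geq\mu d^2$ on all pairs.
\item[(B)] $F$ is \emph{nearly isometric}: $b(\rho^2)\leq\varepsilon$.
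\item[(C)] $F$ is \emph{nearly harmonic}: there is a probability measure
$\omega>0$ on $X$ such that for all $g:X\to\ell_2$,
$$|\En(F,g)|~\leq~\sqrt{\varepsilon\,\En(g)}+\mu^{2k+2}\sum_x\omega(x)\|g(x)\|\,.$$
\end{enumerate}
The aim is Theorem \ref{one-scale:th}, whose bound is linear in $\varepsilon$ up
to a power of $m$. Note that $\varepsilon$ may be exponentially small in $m$.

Call $(M,\pi)$ \emph{admissible} if $M\geq\mu$ and $\pi$ is a measure with
$\pi\geq M\omega$ and $|\pi|=3M$. Then $(Z_t)$ denotes the chain defined by $b$
and $\pi$.

\begin{Lem}\label{moment:lem}
If $(M,\pi)$ is admissible and $0<t\leq s$, then
$$\E\,\rho(Z_0,Z_t)^2\leq\frac{4s\varepsilon}{M}\qquad\mbox{and}\qquad\E\|(P_tF-F)(Z_0)\|^2\leq\frac{4s\varepsilon}{M}\,.$$
\end{Lem}

\begin{proof}
Let $g=F-P_tF$ and $\beta=\En(F,g)$. For $y\geq0$ we have
$ye^{-y}\leq1-e^{-y}\leq\min(1,y)$. By the spectral theorem for $tL$ this gives
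$$\En(g)\leq\beta\,,\qquad\|g\|_\pi^2\leq t\beta\,,\qquad\langle F,g\rangle_\pi\geq t\,\En(F)-t\beta\,.$$
Since $\sum\omega\|g\|\leq\|g\|_\pi/\sqrt M$, property (C) yields
$\sqrt\beta\leq\sqrt\varepsilon+\mu^{2k+2}\sqrt{s/\mu}\leq2\sqrt\varepsilon$. This
proves the second assertion. By Lemma \ref{walk:lem},
$$\E\,\rho(Z_0,Z_t)^2\leq\frac{2}{3M}\big(t\,b(d^2)-\langle F,g\rangle_\pi\big)\leq\frac{2t}{3M}\big(b(\rho^2)+\beta\big)\,,$$
and (B) gives the first.
\end{proof}

Fix a maximal $\mu$-separated set $\Net$, and for $z\in X$ let $\bar z$ be a
nearest point of $\Net$. Let $Q_t(x)$ be the law of $\bar Z_t$ given $Z_0=x$, and
regard $\sqrt{Q_t}$ as a map $X\to\ell_2(\Net)$. The next lemma is an instance of
the entropy method for random walks, cf. \cite{BDKY15}.

\begin{Lem}\label{entropy:lem}
If $(M,\pi)$ is admissible, there is $t\in(0,s)$ with
$\En(\sqrt{Q_t})\leq10^{-4}M$.
\end{Lem}

\begin{proof}
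Let $H(t)$ be the conditional Shannon entropy of $\bar Z_t$ given $Z_0$, so that
$H(0)=0$. Compare $Q_s(x)$ with the law on $\Net$ proportional to
$e^{-\mu d(x,\cdot)}$. Gibbs' inequality and Lemmas \ref{walk:lem} and
\ref{net:lem} give
$$H(s)~\leq~\mu\big(\mu+\sqrt{s/\mu}\big)+m\log(40m/\mu^2)~\leq~Cm^2\,.$$
Here $C$ does not depend on $C_2$, because the first term is at most $1$ for
$m\geq m_0$. For $t>0$, each coordinate of $Q_t$ is either positive or identically
zero on each connected component of the graph $\{b>0\}$. We may therefore
differentiate. With $(p-q)(\log p-\log q)\geq4(\sqrt p-\sqrt q)^2$ we obtain
$$H'(t)~=~\frac{\En(Q_t,\log Q_t)}{3M}~\geq~\frac{4\,\En(\sqrt{Q_t})}{3M}\,.$$
If $C_2$ is large, the mean value theorem gives the assertion.
\end{proof}

\subsection{Nearly Harmonic Maps Have Low Rank}

\begin{Def}\label{flat:def}
A \emph{flattening of rank $l$} is a finite family of functions
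$\psi_i:X\to[0,1]$ with $\sum_i\psi_i^2=1$, together with linear subspaces
$V_i\subset\ell_2$ of dimension at most $l$. Let $G_i$ be the orthogonal
projection of $F$ to $V_i^\perp$. The \emph{cost} $\eta$ and the \emph{residual}
$\nu$ of the flattening are
$$\eta=\sum_i\En(\psi_i)\,,\qquad\nu=\sum_i\sum_{\{x,y\}}b_{xy}\,\psi_i(x)\psi_i(y)\,\|G_i(x)-G_i(y)\|^2\,.$$
\end{Def}

The following theorem is proved in the appendix. It makes no use of curvature.

\begin{Th}[Flattening Theorem]\label{flat:th}
There is a flattening of rank $k$ with $\eta\leq\mu$ and
$\nu\leq Cm^4\varepsilon$.
\end{Th}

\begin{Cor}\label{flat:cor}
Let $(M,\pi)$ be admissible, $0<t\leq s$ and $0<\sigma\leq1$. Given $Z_0$, draw an
index $I$ of this flattening with probabilities $\psi_i(Z_0)^2$, independently of
$Z_t$. Then the distance from $F(Z_t)-F(Z_0)$ to $V_I$ exceeds $\sigma$ with
probability at most $Csm^4\varepsilon/(M\sigma^2)$.
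\end{Cor}

\begin{proof}
The kernel $\kappa(x,y)=\sum_i\psi_i(x)\psi_i(y)e^{-\|\Delta G_i\|^2/\sigma^2}$ is
positive semidefinite with unit diagonal. So $2(1-\kappa)=\|\Delta\Theta\|^2$ for
some map $\Theta:X\to\ell_2$, and $\En(\Theta)\leq\eta+2\nu/\sigma^2$. Let $p$ be
the probability in question, conditioned on $(Z_0,Z_t)=(x,y)$. By the
Cauchy--Schwarz inequality,
$$\kappa(x,y)^2~\leq~\sum_i\psi_i(x)^2e^{-2\|\Delta G_i\|^2/\sigma^2}~\leq~1-p/2\,.$$
Hence $p\leq2\|\Delta\Theta\|^2$, and Lemma \ref{walk:lem} applies to $\Theta$.
\end{proof}

\subsection{Stability of Means}

By Lemma \ref{moment:lem}, $F(Z_0)$ is nearly the conditional mean of $F(Z_t)$. A
single value of $Z_t$, however, may have very small weight in this mean. We now
show that its weight can be raised to the order $1/k$. Put
$$K=600k+3\,,\qquad\sigma=\frac1{6K}\,.$$

\begin{Def}
An ordered pair $(z,x)$ is \emph{balanced} if there is a measure $\lambda\geq0$ on
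$X$ with $\lambda(x)\geq1$ and
$$|\lambda|\leq K\,,\quad\sum_w\lambda(w)\rho(z,w)^2\leq K\sigma^2\,,\quad\Big\|\sum_w\lambda(w)\big(F(w)-F(z)\big)\Big\|\leq K\sigma\,.$$
\end{Def}

\begin{Th}[Stability Theorem]\label{stable:th}
Let $(M,\pi)$ be admissible with $M\geq C_3m^{16}\varepsilon$, and let
$0<t\leq s$. Then $(Z_0,Z_t)$ is balanced with probability at least $9/10$.
\end{Th}

\begin{proof}
Let $I$ be as in Corollary \ref{flat:cor} and put $U=F(Z_t)-F(Z_0)$. Note that
$sm^4/\sigma^2\leq Cm^{16}$. If $C_3$ is large, then Lemma \ref{moment:lem},
Markov's inequality and Corollary \ref{flat:cor} show that, outside an event of
probability $1/20$,
\begin{align}
\E\big(\rho(Z_0,Z_t)^2\,\big|\,Z_0\big)&\leq\sigma^2\,,&\|\E(U\,|\,Z_0)\|&\leq\sigma\,,\label{good1:eq}\\
\rho(Z_0,Z_t)&\leq\sigma\,,&\operatorname{dist}(U,V_I)&\leq\sigma\,.\label{good2:eq}
\end{align}
Condition on $I=i$ and on $Z_0=z$, where $z$ satisfies (\ref{good1:eq}). The law
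of $Z_t$ is then $P_t(z,\cdot)$. Write $u_w=F(w)-F(z)$, and for $u\in\ell_2$
define
$$\Gamma(u)=\inf_{\tau\geq0}\bigg\{\sum_w\tau(w)\Big(1+\frac{\rho(z,w)^2}{\sigma^2}\Big)+\frac1\sigma\Big\|u+\sum_w\tau(w)u_w\Big\|\bigg\}\,.$$
This function is nonnegative and sublinear. It satisfies
$\Gamma(u)\leq\|u\|/\sigma$ and $\Gamma(-u_w)\leq1+\rho(z,w)^2/\sigma^2$. By the
Hahn--Banach theorem, $\Gamma(u)=\sup_{v\in\mathcal K}\langle v,u\rangle$, where
every $v\in\mathcal K$ satisfies
$$\|v\|\leq1/\sigma\qquad\mbox{and}\qquad\langle v,u_w\rangle\geq-1-\rho(z,w)^2/\sigma^2\quad\mbox{for all }w\,.$$
By (\ref{good1:eq}), $\langle v,U\rangle$ has mean at most $1$, and its negative
part has mean at most $2$. Hence $\E|\langle v,U\rangle|\leq5$.

Let $\xi$ be the projection of $U$ to $V_i$ if
$\operatorname{dist}(U,V_i)\leq\sigma$, and let $\xi=0$ otherwise. Then
$\E|\langle v,\xi\rangle|\leq6$ for all $v\in\mathcal K$. The values that $\xi$
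takes with positive probability span a space $V$ of dimension at most $k$, and
$v\mapsto\E|\langle v,\xi\rangle|$ is a norm on $V$. Take an Auerbach basis $(v_l)$
for this norm, that is, a basis of unit vectors whose coordinate functionals have
norm one. The projection to $V$ of any $v\in\mathcal K$ has coordinates of modulus
at most $6$. Therefore
$$\Gamma(\xi)\leq6\sum_l|\langle v_l,\xi\rangle|\qquad\mbox{and}\qquad\E\,\Gamma(\xi)\leq6k\,.$$
So $\Gamma(\xi)\leq600k$ with conditional probability at least $99/100$.

Altogether, with probability at least $9/10$ we have (\ref{good2:eq}) and
$\Gamma(U)\leq\Gamma(\xi)+1\leq600k+1$. In this event choose $\tau$ for which the
expression defining $\Gamma(U)$ is at most $600k+2$. Adding a unit mass at $Z_t$ to
$\tau$ gives the required measure $\lambda$.
\end{proof}

\subsection{The Estimate at One Scale}

\begin{Th}\label{one-scale:th}
Assume (A), (B) and (C). Let $a$ be a stress supported on pairs with $d\geq1$, such
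that $\En_a\leq\En_b$ and $\En_a(F)\leq\varepsilon$. Then its total weight
$M=a(1)$ satisfies $M\leq C_3m^{16}\varepsilon$.
\end{Th}

\begin{proof}
Suppose not. With $\pi(x)=\sum_ya_{xy}+M\omega(x)$, the pair $(M,\pi)$ is
admissible. Take $t$ from Lemma \ref{entropy:lem}, and draw an ordered pair $(x,y)$
with probability $a_{xy}/(2M)$.

The total variation distance of $Q_t(x)$ and $Q_t(y)$ is at most
$\|\sqrt{Q_t(x)}-\sqrt{Q_t(y)}\|$. Since $\En_a(\sqrt{Q_t})\leq10^{-4}M$, its mean
is at most $1/100$. Hence we can draw $z$ from $P_t(x,\cdot)$ and $z'$ from
$P_t(y,\cdot)$ in such a way that $\bar z=\bar z'$ with probability at least
$99/100$.

The laws of $x$ and $y$ are bounded by $\frac32\pi/|\pi|$. By reversibility, the
laws of $(z,x)$ and $(z',y)$ are thus bounded by $\frac32$ times the law of
$(Z_0,Z_t)$. By Theorem \ref{stable:th}, each of these two pairs fails to be
balanced with probability at most $3/20$. Finally, $\|F(x)-F(y)\|^2>1/2$ has
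probability at most $2\varepsilon/M\leq1/100$. So there exist points $x,y,z,z'$
such that $(z,x)$ and $(z',y)$ are balanced, with measures $\lambda$ and
$\lambda'$, and
$$d(z,z')\leq2\mu\,,\qquad\rho(x,y)^2\geq1/2\,.$$
For every $w$, the Lipschitz property of $F$ and (A) give
\begin{align*}
\rho(z,w)^2&\leq\rho(z',w)^2+8\mu\,d(z',w)+4\mu^2\\
&\leq\rho(z',w)^2+\mu\,d(z',w)^2+20\mu~\leq~2\rho(z',w)^2+\sigma^2\,.
\end{align*}
Consequently $\lambda''=\lambda+\lambda'$ satisfies
$$|\lambda''|\leq2K\,,\quad\sum_w\lambda''(w)\rho(z,w)^2\leq4K\sigma^2\,,\quad\Big\|\sum_w\lambda''(w)\big(F(w)-F(z)\big)\Big\|\leq3K\sigma\,.$$
It gives mass at least one to each of $x$ and $y$. Lemma \ref{mean:lem} now yields
$$1~\leq~2\rho(x,y)^2~\leq~16K^2\sigma^2+18K^2\sigma^2~=~\frac{34}{36}\,,$$
a contradiction.
\end{proof}

\section{Summation over Scales}\label{sum:scn}

\begin{proof}[Proof of Theorem \ref{range:th}]
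Let $m=\lceil\max(n,2\log_2J,m_0)\rceil$, define $\mu$ and $k$ as in Section
\ref{prelim:scn}, and put $W=m(2k+2)+2\leq Cm^6$.

Let $a$ be a stress on the pairs with $r\leq d<2^Jr$, normalized by $a(d^2)=1$. We
will find a $1$-Lipschitz map $g$ with $\En_a(g)\geq cm^{-22}$. By the minimax
theorem, one map then serves for all such $a$. Stresses supported on a single pair
show that this map proves the theorem.

Denote by $a^j$ and $a^{\geq j}$ the restrictions of $a$ to the pairs with
$2^jr\leq d<2^{j+1}r$ and with $d\geq2^jr$. Let $A_j$ be the maximum of
$\En_{a^{\geq j}}$ over all $1$-Lipschitz maps. Then
$$1\geq A_0\geq A_1\geq\cdots\,,\qquad A_j=0\quad\mbox{for }j\geq J\,.$$
We claim that for $0\leq j<J$,
\begin{equation}\label{step:eq}
a^j(d^2)~\leq~4C_3m^{16}\,\varepsilon_j\,,\qquad\mbox{where }\varepsilon_j=A_j-A_{j+W}+\mu\,.
\end{equation}
Neither side changes if distances are divided by $2^jr$ and weights are multiplied
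by $(2^jr)^2$. So assume $2^jr=1$.

Lemma \ref{dual:lem} provides a stress $b$ with $\En_{a^{\geq j}}\leq\En_b$ and
$b(d^2)\leq A_j$. Write $a^+=a^{\geq j+W}$. Let $F$ be $\sqrt{1-\mu}$ times a
$1$-Lipschitz maximizer of $\En_{a^+}$. Thus the stress is optimal from scale $j$
on, while the map is optimal from scale $j+W$ on. Property (A) is clear. The
quadratic form $\mathcal Q=\En_b-\En_{a^+}$ satisfies
$0\leq\En_{a^j}\leq\mathcal Q\leq\En_b$, and
$$b(\rho^2)+\mathcal Q(F)~=~b(d^2)-\En_{a^+}(F)~\leq~A_j-(1-\mu)A_{j+W}~\leq~\varepsilon_j\,.$$
This gives (B) as well as $\En_{a^j}(F)\leq\varepsilon_j$. By the Cauchy--Schwarz
inequality for $\mathcal Q$,
$$|\En_b(F,g)|\leq|\mathcal Q(F,g)|+|\En_{a^+}(F,g)|\leq\sqrt{\varepsilon_j\En_b(g)}+\sum_x\Big(\sum_ya^+_{xy}d(x,y)\Big)\|g(x)\|\,.$$
The coefficients in the last sum add up to
$2a^+(d)\leq2^{1-W}a^+(d^2)\leq\frac12\mu^{2k+2}$. Hence they are bounded by
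$\mu^{2k+2}\omega$ for some probability measure $\omega>0$, which is (C). Since
$a^j(d^2)\leq4a^j(1)$, Theorem \ref{one-scale:th} gives (\ref{step:eq}).

Summing over $j$ we arrive at
$$1~\leq~4C_3m^{16}\,(WA_0+J\mu)\,.$$
As $J\mu\leq2^{-m/2}$, the second term contributes at most $1/2$. Hence
$A_0\geq cm^{-22}$.
\end{proof}

\section{Discussion}

Nonnegatively curved spaces contain the square root of every finite metric, and so
they are in general much more flexible hosts than Hilbert space. Corollary
\ref{host:cor} shows that almost all of this flexibility needs high dimension. For
$N$ points of bounded doubling dimension, the results can be summarized as follows:
{\it\begin{itemize}
\item[--] Condition \ref{LSS:cond} alone gives Euclidean distortion
$(\log\log N)^{O(1)}$,
\item[--] every lower bound for the Euclidean distortion holds in every
nonnegatively curved space, up to a factor of that size.
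\end{itemize}}
The ambient space plays no role in these bounds. In particular, for Wasserstein
spaces they depend neither on the dimension of the underlying Euclidean space nor
on the number of atoms of the measures. We have made no attempt to optimize the
exponents $11$ and $12$.

We have not proved that every doubling subset of a nonnegatively curved space
embeds bi-Lipschitzly into Hilbert space. The loss occurs because the decrements
$\varepsilon_j$ may be as small as $1/J$. The walk then spreads over polynomially
many, in $J$, cells of the scale under consideration, and the entropies in Lemma
\ref{entropy:lem} and in the appendix grow with $\log J$. A bound independent of
$J$ would seem to need a second monotone quantity that controls the scales at which
these entropies are really large. The target of such an embedding would have to be
infinite dimensional, since \cite{OAI26} constructs a doubling subset of Hilbert
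space with no bi-Lipschitz embedding into a finite dimensional normed space.

\appendix
\section{Proofs}

We keep the assumptions of Section \ref{prelim:scn}. By (A), every flattening has
$\nu\leq\En(F)\leq1$. The following lemma raises the rank by one and removes a
definite fraction of the residual. Its smoothing kernel is a soft version of the
partitions of unity used for Lipschitz extension, cf. \cite{LN05}.

\begin{Lem}\label{round:lem}
There are absolute constants $C_0,c_0>0$ with the following property. Consider a
flattening of rank $l$ with cost $\eta$ and residual $\nu\geq C_0m^4\varepsilon$.
Let $0<R\leq\mu^{-2k}$ satisfy $R^2\eta\leq\mu^3$. Then there is a flattening of
rank $l+1$ with
$$\eta'\leq\eta+C_0R^{-2}\qquad\mbox{and}\qquad\nu'\leq(1-c_0m^{-4})\,\nu\,.$$
\end{Lem}

\begin{proof}
For a family of symmetric functions $\phi_i$ on pairs write
$$\av{\phi}=\sum_i\sum_{\{x,y\}}b_{xy}\,\psi_i(x)\psi_i(y)\,\phi_i(x,y)\,,$$
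so that $\nu=\av{\|\Delta G\|^2}$. Note that $\sum_i\psi_i(x)\psi_i(y)\leq1$. We
drop the index $i$ as long as it is fixed.

\emph{Step 1: smoothing.}
Define the pseudometric $q=(\|\Delta G\|+\sqrt\mu\,d)/R$. Since $\nu\geq\mu$,
\begin{equation}\label{q:eq}
\sqrt\mu\,d/R\leq q\leq2d/R\,,\qquad\av{R^2q^2}\leq2\nu+2\mu\leq4\nu\,.
\end{equation}
On a maximal $R$-separated set, let $p_x$ be the probability measure proportional
to $e^{-q(x,\cdot)}$. Then $p_y\leq e^{2q(x,y)}p_x$. The normalizing sum is at least
$e^{-2}$, so Lemma \ref{net:lem} gives
$\sum_wp_x(w)e^{q(x,w)/2}\leq e^2(80m/\sqrt\mu)^m\leq e^{Cm^2}$. By Markov's
inequality, $q(x,\cdot)$ has an exponential tail beyond $Cm^2$, whence
\begin{equation}\label{second:eq}
\Big(\sum_wp_x(w)\,q(x,w)^2\Big)^{1/2}\leq Cm^2\,.
\end{equation}
Put $S(x)=\sum_wp_x(w)G(w)$. Let $\mathbf e_{ww'}$ be the unit vector in the
direction of $G(w)-G(w')$, and zero if this difference vanishes. We claim that for
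every pair $x,y$ and every $v\in\ell_2$, with $q=q(x,y)$,
\begin{equation}\label{key:eq}
|\langle v,\Delta S\rangle|~\leq~Cm^2Rq\,\Big(\sum_{w,w'}p_x(w)p_y(w')\,\langle v,\mathbf e_{ww'}\rangle^2\Big)^{1/2}.
\end{equation}
Indeed,
\begin{align*}
\Delta S&=\sum_{w,w'}p_x(w)p_y(w')\,\big(G(w)-G(w')\big)\\
&=\frac12\sum_{w,w'}\big(p_x(w)p_y(w')-p_y(w)p_x(w')\big)\big(G(w)-G(w')\big)\,.
\end{align*}
By (\ref{second:eq}), the norm of $G(w)-G(w')$ in $L^2(p_x\otimes p_y)$ is at most
$R(Cm^2+q)$. If $q>1$, apply the Cauchy--Schwarz inequality to the first
expression. If $q\leq1$, apply it to the second, whose coefficients have modulus at
most $Cq\,p_x(w)p_y(w')$. This proves (\ref{key:eq}).

The map $h=G-S$ takes values in $V^\perp$. By (\ref{second:eq}) and
(\ref{key:eq}),
\begin{equation}\label{h:eq}
\|h\|\leq Cm^2R\,,\qquad\|\Delta h\|\leq Cm^2Rq\,.
\end{equation}

\emph{Step 2: harmonicity.}
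We test (C) with $g=\sum_i\psi_i^2h_i$. We have
$$\Delta g=\sum_i\psi_i(x)\psi_i(y)\,\Delta h_i+\zeta\,,\qquad\zeta=\sum_i\Delta\psi_i\,\big(\psi_i(x)h_i(x)+\psi_i(y)h_i(y)\big)\,.$$
By (\ref{h:eq}) and the Cauchy--Schwarz inequality,
$b(\|\zeta\|^2)\leq Cm^4R^2\eta\leq Cm^4\mu^3$. Together with (\ref{q:eq}) this gives
$\En(g)\leq Cm^4\nu$. Moreover $\|g\|\leq Cm^2R\leq Cm^2\mu^{-2k}$. Since
$\langle\Delta F,\Delta h_i\rangle=\langle\Delta G_i,\Delta h_i\rangle$ and
$\En(F)\leq1$, we obtain
$$\big|\av{\langle\Delta G,\Delta h\rangle}\big|\leq|\En(F,g)|+b(\|\zeta\|^2)^{1/2}\leq Cm^2\big(\sqrt{\varepsilon\nu}+\mu^2+\mu^{3/2}\big)\,.$$
As $\nu\geq C_0m^4\varepsilon\geq C_0m^4\mu$, this is at most $\nu/2$ if $C_0$ is
large. Hence $\av{\langle\Delta G,\Delta S\rangle}\geq\nu/2$. Put
$$\gamma(x,y)=\sum_{w,w'}p_x(w)p_y(w')\,\langle\Delta G,\mathbf e_{ww'}\rangle^2\,.$$
By (\ref{key:eq}) with $v=\Delta G$ and by (\ref{q:eq}),
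$\nu/2\leq Cm^2\sqrt{\nu\av{\gamma}}$. Thus
\begin{equation}\label{gain:eq}
\av{\gamma}~\geq~c_0m^{-4}\,\nu\,.
\end{equation}

\emph{Step 3: the new flattening.}
Its indices are the triples $(i,w,w')$, with
$$\psi_{iww'}(x)=\psi_i(x)\sqrt{p_x(w)p_x(w')}\,,\qquad V_{iww'}=V_i+\mathbb R\,\mathbf e_{ww'}\,,$$
where $p$ and $\mathbf e$ belong to the index $i$. Since
$\mathbf e_{ww'}\perp V_i$,
$$\nu'=\Big[\!\!\Big[\,\sum_{w,w'}\sqrt{p_x(w)p_y(w')\,p_y(w)p_x(w')}\;\big(\|\Delta G\|^2-\langle\Delta G,\mathbf e_{ww'}\rangle^2\big)\Big]\!\!\Big]\,.$$
The last factor is nonnegative and symmetric in $w$ and $w'$. Bounding the geometric
mean by the arithmetic mean therefore gives $\nu'\leq\nu-\av{\gamma}$, and
(\ref{gain:eq}) yields the bound on $\nu'$.

For the cost, put $B=\sum_w\sqrt{p_x(w)p_y(w)}$. Then $\eta'=\eta+2\av{1-B^2}$. We
have $1-B^2\leq\|\sqrt{p_x}-\sqrt{p_y}\|^2\leq Cq^2$. For $q\leq1$ this follows from
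the bound on $p_y/p_x$, and for $q>1$ it is trivial. By (\ref{q:eq}) and $\nu\leq1$,
we get $\eta'\leq\eta+CR^{-2}$.
\end{proof}

\paragraph{Proof of Theorem \ref{flat:th}.}
Start with the single function $\psi=1$ and $V=\{0\}$, which has cost zero. For
$l=0,\ldots,k-1$ apply Lemma \ref{round:lem} with $R_l=\mu^{-2(k-l)}$, and stop as
soon as $\nu<C_0m^4\varepsilon$. Before step $l$ the cost is at most
$C_0\sum_{l'<l}R_{l'}^{-2}\leq2C_0\mu^4R_l^{-2}$, so the hypothesis
$R_l^2\eta\leq\mu^3$ holds. The cost never exceeds $2C_0\mu^4\leq\mu$. If all $k$
steps are carried out, then $\nu\leq\exp(-c_0km^{-4})\leq\mu\leq\varepsilon$,
provided that $C_1\geq1/c_0$. \qed

\begin{thebibliography}{99}

\bibitem[{Alexander et~al.(2024)}]{AKP24}
Alexander, S., Kapovitch, V., Petrunin, A., 2024. Alexandrov Geometry:
Foundations. Vol.~236 of Graduate Studies in Mathematics. American Mathematical
Society.

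\bibitem[{Andoni et~al.(2018)}]{ANN18}
Andoni, A., Naor, A., Neiman, O., 2018. Snowflake universality of Wasserstein
spaces. Ann. Sci. \'Ec. Norm. Sup\'er. 51~(3), 657--700.

\bibitem[{Assouad(1983)}]{As83}
Assouad, P., 1983. Plongements lipschitziens dans $\mathbb R^n$. Bull. Soc. Math.
France 111, 429--448.

\bibitem[{Benjamini et~al.(2015)}]{BDKY15}
Benjamini, I., Duminil-Copin, H., Kozma, G., Yadin, A., 2015. Disorder, entropy
and harmonic functions. Ann. Probab. 43, 2332--2373.

\bibitem[{Bourgain(1985)}]{Bo85}
Bourgain, J., 1985. On Lipschitz embedding of finite metric spaces in Hilbert
space. Israel J. Math. 52, 46--52.

\bibitem[{Colding and Minicozzi(1997)}]{CM97}
Colding, T.~H., Minicozzi, W.~P., 1997. Harmonic functions on manifolds. Ann. of
Math. 146, 725--747.

\bibitem[{Eriksson-Bique(2018)}]{EB18}
Eriksson-Bique, S., 2018. Quantitative bi-Lipschitz embeddings of
bounded-curvature manifolds and orbifolds. Geom. Topol. 22, 1961--2026.

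\bibitem[{Gupta et~al.(2003)}]{GKL03}
Gupta, A., Krauthgamer, R., Lee, J.~R., 2003. Bounded geometries, fractals, and
low-distortion embeddings. Proc. 44th IEEE Symposium on Foundations of Computer
Science, 534--543.

\bibitem[{Kleiner(2010)}]{Kl10}
Kleiner, B., 2010. A new proof of Gromov's theorem on groups of polynomial growth.
J. Amer. Math. Soc. 23, 815--829.

\bibitem[{Krauthgamer et~al.(2005)}]{KLMN05}
Krauthgamer, R., Lee, J.~R., Mendel, M., Naor, A., 2005. Measured descent: a new
embedding method for finite metrics. Geom. Funct. Anal. 15, 839--858.

\bibitem[{Laakso(2002)}]{La02}
Laakso, T.~J., 2002. Plane with $A_\infty$-weighted metric not bilipschitz
embeddable to $\mathbb R^n$. Bull. London Math. Soc. 34, 667--676.

\bibitem[{Lang and Plaut(2001)}]{LP01}
Lang, U., Plaut, C., 2001. Bilipschitz embeddings of metric spaces into space
forms. Geom. Dedicata 87, 285--307.

\bibitem[{Lang and Schroeder(1997)}]{LS97}
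Lang, U., Schroeder, V., 1997. Kirszbraun's theorem and metric spaces of bounded
curvature. Geom. Funct. Anal. 7, 535--560.

\bibitem[{Lee and Naor(2005)}]{LN05}
Lee, J.~R., Naor, A., 2005. Extending Lipschitz functions via random metric
partitions. Invent. Math. 160, 59--95.

\bibitem[{Letrouit and M\'erigot(2026)}]{LM26}
Letrouit, C., M\'erigot, Q., 2026. Embedding large subsets of Wasserstein spaces
into Banach spaces. arXiv:2610.12029.

\bibitem[{Linial et~al.(1995)}]{LLR95}
Linial, N., London, E., Rabinovich, Y., 1995. The geometry of graphs and some of
its algorithmic applications. Combinatorica 15, 215--245.

\bibitem[{Matou\v{s}ek(1996)}]{Ma96}
Matou\v{s}ek, J., 1996. On the distortion required for embedding finite metric
spaces into normed spaces. Israel J. Math. 93, 333--344.

\bibitem[{Ohta(2009)}]{Oh09}
Ohta, S., 2009. Markov type of Alexandrov spaces of non-negative curvature.
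Mathematika 55, 177--189.

\bibitem[{OpenAI(2026)}]{OAI26}
OpenAI, 2026. A doubling Hilbert subset with no finite-dimensional bi-Lipschitz
embedding. Preprint, github.com/openai/math.

\bibitem[{Schoenberg(1938)}]{Sc38}
Schoenberg, I.~J., 1938. Metric spaces and positive definite functions. Trans.
Amer. Math. Soc. 44, 522--536.

\bibitem[{Sturm(1999)}]{St99}
Sturm, K.-T., 1999. Metric spaces of lower bounded curvature. Exposition. Math.
17, 35--47.

\bibitem[{Sturm(2006)}]{St06}
Sturm, K.-T., 2006. On the geometry of metric measure spaces I. Acta Math. 196,
65--131.

\bibitem[{Yokota(2012)}]{Yo12}
Yokota, T., 2012. A rigidity theorem in Alexandrov spaces with lower curvature
bound. Math. Ann. 353, 305--331.

\bibitem[{Zolotov(2019)}]{Zo19}
Zolotov, V., 2019. Bi-Lipschitz embeddings of $SRA$-free spaces into Euclidean
spaces. arXiv:1906.02477.

\end{thebibliography}

\end{document}
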